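\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Partition numbers modulo $2$ and $3$]{Partition numbers modulo $2$ and $3$ in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every residue class modulo $t$ the partition function $p(n)$ takes both parities, and two different values modulo $3$, with $n \ll t^{11/3}$. We also show that $p(n)$ is prime to $3$ for $\gg X^{8/13}/\log X$ integers $n \le X$.
\end{abstract}

\maketitle

\section{Introduction}
Let $p(n)$ count the ways of writing $n$ as an unordered sum of positive integers. The values $p(0),p(1),\dots,p(10)$ are
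$$
1,\ 1,\ 2,\ 3,\ 5,\ 7,\ 11,\ 15,\ 22,\ 30,\ 42.
$$
Computations going back to Parkin and Shanks \cite{PS} suggest that this sequence behaves randomly modulo $2$, and the same is expected modulo $3$. Subbarao \cite{Su} conjectured that $p(n)$ takes both parities infinitely often in every arithmetic progression. Ono \cite{On} proved the even case. Radu \cite{Ra} proved the odd case, and also showed that there is no progression on which $p(n)$ is always divisible by $3$.

As with Dirichlet's theorem on primes, the next question is how long one has to wait. For $\ell \in \{2,3\}$ and $0 \le r < t$, put
$$
n_\ell(r,t) := \inf\{\, n \geq 0 : n \equiv r \ (\mathrm{mod}\ t),\ \ p(n) \not\equiv p(r) \ (\mathrm{mod}\ \ell) \,\}.
$$
Thus $n_2(r,t)$ is the first index by which both parities have appeared in the class of $r$ modulo $t$. For instance, $n_2(1,2)=9$.

The problem of bounding the first even and the first odd value in a progression is posed by Griffin and Ono \cite{GO}. The best general result that we know of comes from combining \cite{On} with \cite{Ra}, and places the first odd value at an index $O(t^7)$. More is known when $t \ge 5$ is prime and $r$ is the residue $\delta_t$ with $24\delta_t \equiv 1 \pmod t$, which is the class occurring in Ramanujan's congruences. Here Griffin and Ono showed that $p(t\nu+\delta_t)$ is odd for some $\nu < (t^2-1)/24$, so that the index is $O(t^3)$. Our first two theorems improve these bounds and cover both parities. All implied constants in this paper are absolute.

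\begin{thm} \label{main1}
Let $\ell \in \{2,3\}$. For all integers $0 \le r<t$ we have
\begin{equation} \label{every}
n_\ell(r,t) \ll t^{11/3}.
\end{equation}
If $t$ is prime, then moreover
\begin{equation} \label{average}
\frac1t \sum_{r=0}^{t-1} n_\ell(r,t) \ll t^{8/3}.
\end{equation}
\end{thm}

\begin{thm} \label{main2}
For primes $t \ge 5$ we have
$$
n_2(\delta_t,t) \ll t^{5/3}.
$$
\end{thm}

The same argument counts values modulo $3$. Bella\"iche, Green and Soundararajan \cite{BGS} proved that, for any fixed prime, the number of $n \le X$ with $p(n)$ not divisible by that prime is at least a constant times $\sqrt X/\log\log X$. For the prime $2$, Wang \cite{Wa} has recently raised the exponent to $3/4-\epsilon$. For the prime $3$ we know of no earlier bound with an exponent larger than $1/2$.

\begin{thm} \label{main3}
For every integer $c$ and all large $X$ we have
$$
\#\{\, n \le X : p(n) \not\equiv c \ (\mathrm{mod}\ 3) \,\} \gg \frac{X^{8/13}}{\log X}.
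$$
\end{thm}

The proofs compare the zeros and poles of a norm, as in Sturm's theorem \cite{St}. The difficulty is the pole of the generating function. For $t$ prime to $\ell$, the series attached to a class modulo $t$ has conjugates with poles of order about $t$. We deal with these by dissecting a second time, modulo a large power $K$ of $\ell$. In characteristic $\ell$ the pieces of this dissection are conjugate to one another. A long run of equal coefficients constrains all of the pieces, while each polar term lands in only one. The average cost of the pole therefore falls to $t/K$. In exchange the pieces acquire poles of order $O(K^2)$ at $j=0$, and we balance the two costs by taking $K$ near $t^{1/3}$.

The fields generated by the pieces belong to Igusa's tower \cite{Ig2}. We handle them with a result of Deligne and Rapoport, whose use for partitions is due to Radu \cite{Ra}. Collecting coefficients from the multiples of a varying prime, as we do for Theorem \ref{main3}, goes back to Kohnen and Ono \cite{KO}. We do not assume the theorems of \cite{On} and \cite{Ra}.

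Section 2 introduces the series attached to progressions and counts their conjugates. Section 3 treats dissections modulo powers of $\ell$. Section 4 contains an upper and a lower bound for the order of vanishing of a quadratic expression in the pieces, and Section 5 compares these to prove the three theorems.

\section{Preliminaries}
Throughout, $\ell \in \{2,3\}$ and
$$
(g,h) := \begin{cases} (8,3) & \text{if } \ell=2,\\ (3,8) & \text{if } \ell=3. \end{cases}
$$
So $gh=24$, and $d^2 \equiv 1 \pmod g$ whenever $\ell \nmid d$. Write $e(z)=e^{2\pi i z}$ and $q=e(z)$. Fix a place of $\overline{\mathbb Q}$ above $\ell$, with valuation ring $\mathcal O$ and residue field $k=\overline{\F}_\ell$. We reduce $q$-expansions with coefficients in $\mathcal O$ into the field
$$
\mathcal P := \bigcup_{\ell \nmid M} k((q^{1/M})).
$$
The least exponent of a series in $\mathcal P$ is denoted by $\ord$. We keep the names of roots of unity, and of the modular invariant $j$, after reduction.

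Let $x$ be the reduction of $\Delta=\eta^{24}$. Since $E_4 \equiv 1 \pmod{240}$, we have $x=1/j$. The extensions $\mathcal P \supset k((q))=k((x)) \supset k(x)$ are separable. Hence any element of $\mathcal P$ that is algebraic over $k(j)$ is separable over it. As $g$ is a power of $\ell$, the reduction of $\eta^{-g}$ is
$$
f := \sum_{n \ge 0} p(n) q^{(24n-1)/h}, \qquad \text{and} \qquad f^h=j.
$$

From now on $m$ is a positive integer prime to $\ell$. Let $\gamma$ run over the matrices $\left(\begin{smallmatrix} a&b\\0&d \end{smallmatrix}\right)$ with $ad=m$, $0 \le b<d$ and $\gcd(a,b,d)=1$. The reduction of $\eta(\gamma z)^{-g}$ is
\begin{equation} \label{fgamma}
f_\gamma := \sum_{n \ge 0} p(n)\, e\Bigl(\frac{b(24n-1)}{hd}\Bigr) q^{(24n-1)m/(hd^2)}.
\end{equation}
The series $j_\gamma := f_\gamma^h$ have distinct leading terms. They are the roots of the reduced modular polynomial $\Phi_m(j,Y)$, which is monic in $Y$. We quote the following theorem of Igusa \cite{Ig1}.

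\begin{prop} \label{igusa}
The polynomial $\Phi_m(j,Y)$ is irreducible over $k(j)$, and its Galois group is a quotient of $\SL_2(\Z/m\Z)$.
\end{prop}

Let $F_m$ be the field generated over $k(j)$ by the $f_\gamma$, and let $V_m$ be their span over $k$. The field $F_m$ is the splitting field of $\Phi_m(j,Y^h)$, and the group
$$
\mathcal G_m := \Gal(F_m/k(j))
$$
permutes the lines $kf_\gamma$ transitively. In particular it acts on $V_m$.

\begin{lem} \label{noell}
The group $\mathcal G_m$ has no nontrivial quotient of $\ell$-power order.
\end{lem}

\begin{proof}
The subgroup fixing all $j_\gamma$ has exponent dividing $h$, so such a quotient is a quotient of $\SL_2(\Z/m\Z)$. That group is generated by two unipotent elements of order dividing $m$, and $\ell \nmid m$.
\end{proof}

For $0 \le r<m$, put $\alpha=(24r-1)/(hm)$ and $\gamma_b=\left(\begin{smallmatrix} 1&b\\0&m \end{smallmatrix}\right)$. By \eqref{fgamma},
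\begin{equation} \label{Grm}
G_{r,m} := \sum_{\nu \ge 0} p(m\nu+r) q^{\alpha+g\nu} = \frac1m \sum_{b=0}^{m-1} e(-b\alpha) f_{\gamma_b} \in V_m.
\end{equation}
This series is not zero. Indeed, some $\sigma \in \mathcal G_m$ carries $f_{\gamma_0}$ to a multiple of $f(q^m)$. This is the only $f_\gamma$ containing the exponent $-m/h$, so $\sigma G_{r,m}$ contains that exponent too.

\begin{lem} \label{lines}
In \textup{(ii)} and \textup{(iii)}, let $t \ge 5$ be prime.
\begin{enumerate}
\item[(i)] The $\mathcal G_m$-orbit of the line $kG_{r,m}$ consists of at most $(24m)^2$ lines.
\item[(ii)] Let $m \in \{t,t^2\}$, and let $R$ be the set of the $t-1$ residues $0 \le r<m$ with $\gcd(24r-1,m)=m/t$. The orbits of the lines $kG_{r,m}$ with $r \in R$ contain at most $12t^2$ lines altogether.
\item[(iii)] If $\ell=2$, then $G_{\delta_t,t}+f(q^t)$ spans a $\mathcal G_t$-stable line in $V_t$.
\end{enumerate}
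\end{lem}

\begin{proof}
The series $G_{r,m}/f$ is the reduction of
$$
\Psi_{r}(z) := \frac1m \sum_{b=0}^{m-1} e(-b\alpha) \Bigl(\frac{\eta(z)}{\eta(\gamma_b z)}\Bigr)^{g}.
$$
The transformation law of $\eta$ shows that $\Psi_r$ is invariant under $\Gamma(24m)$. It also shows that, for $A \in \SL_2(\Z)$, the function $\Psi_r \circ A$ is an $\mathcal O$-linear combination of the functions $(\eta(z)/\eta(\gamma z))^g$. The coefficients of
$$
\prod_{A \in \Gamma(24m)\backslash \SL_2(\Z)} (Y-\Psi_r \circ A)
$$
are thus modular functions of level one, holomorphic on the upper half plane, with expansions over $\mathcal O$. So they lie in $\mathcal O[j]$. The conjugates of $f$ over $k(j)$ are scalar multiples of $f$. It follows that every conjugate of $G_{r,m}$ is a scalar multiple of $f$ times the reduction of some $\Psi_r \circ A$. Proportional functions with nonzero reductions have proportional reductions. For (i) and (ii) it is therefore enough to count the complex lines $\mathbb C\,(\Psi_r \circ A)$.

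The exponents of $\Psi_r$ are all congruent modulo $1$, so $z \mapsto z+1$ preserves the line $\mathbb C\Psi_r$. Hence so does $\Gamma_1(24m)$, which has index at most $(24m)^2$. This proves (i).

For (ii), recall that $\eta(hz)^{-g}$ has weight $-g/2$ on $\Gamma_0(h^2)$. Let $H$ be this function if $m=t$, and its image under $U_t$ if $m=t^2$. In either case $H$ is weakly holomorphic of weight $-g/2$ on $\Gamma_0(h^2t)$, with a character. For $v$ prime to $t$, let $H_v$ be the part of $H$ with exponents congruent to $v$ modulo $t$. This is a combination of the twists of $H$ by the characters $\psi$ modulo $t$. Such a twist has level $h^2t^2$, and its character is that of $H$ times $\psi^2$. (For half-integral weight see \cite[Proposition 1.5 and Lemma 3.6]{Sh}; the proofs allow poles at the cusps.) So a matrix in $\Gamma_0(h^2t^2)$ with upper left entry $a$ takes $H_v$ to a multiple of $H_{a^2v}$. For $r \in R$ we have
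$$
\Psi_r(z) = \eta(z)^g H_v\Bigl(\frac{z}{ht}\Bigr), \qquad v = \frac{(24r-1)t}{m}.
$$
Thus the $t-1$ lines $\mathbb C\Psi_r$ are permuted by the matrices whose off-diagonal entries are divisible by $ht$. Together with $z \mapsto z+1$ these generate $\Gamma_0(ht)$, which has index at most $12(t+1)$. This proves (ii).

For (iii), the series in question contains the term $q^{-t/3}$, so it is not zero. It is the reduction of
$$
S(z) := \phi(tz)+\sum_{b=0}^{t-1} \phi\Bigl(\frac{z+3b}{t}\Bigr), \qquad \phi := E_4/\eta^8.
$$
The function $\phi=j^{1/3}$ is invariant under the subgroup $\Gamma'$ of index $3$ in $\SL_2(\Z)$ that lies over the quaternion subgroup of $\SL_2(\F_3)$. That quaternion group is normal in $\mathrm{GL}_2(\F_3)$, and the $t+1$ matrices of determinant $t$ occurring in $S$ agree up to sign modulo $3$. Hence $\Gamma'$ permutes the terms of $S$. Also $S(z+1)=e(-t/3)S(z)$. So $S^3 \in \Z[j]$, which gives (iii).
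\end{proof}

\section{Dissections Modulo Powers of $\ell$}
Let $K>1$ be a power of $\ell$. The exponents of a series $G \in \mathcal P$ are $\ell$-adic integers. For $s \in \Z/K\Z$ we may therefore define $G[s]$ to be the sum of the terms of $G$ whose exponents are congruent to $s$ modulo $K$. We use the same notation for series in $\Z[[q]]$. Let $\mathcal S$ be the group of squares in $(\Z/K\Z)^\times$. It is an $\ell$-group, and if $g \mid K$ it consists of the classes congruent to $1$ modulo $g$. Let $E_K$ be the field generated over $k$ by the $x[s]$. It contains their sum $x$.

We need the following special case of \cite[Corollaire VII.3.12]{DR}.

\begin{prop} \label{dr}
Let $N$ be a power of $\ell$, let $A \in \Gamma_0(N)$, and let $F$ be a holomorphic modular form of integral weight on $\Gamma_1(N)$. Suppose that $F$ and $F|A$ have integer Fourier coefficients. If $F \equiv 0 \pmod \ell$, then $F|A \equiv 0 \pmod \ell$.
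\end{prop}

\begin{lem} \label{EK}
The extension $E_K/k(j)$ is Galois. Its automorphisms are exactly the maps $\tau_u$, $u \in \mathcal S$, given by $\tau_u(x[s])=x[us]$. Each $j^{2K^2}x[s]$ is integral over $k[j]$.
\end{lem}

\begin{proof}
We first show that a holomorphic form $F$ of weight $12w$ on $\Gamma_0(K^2)$ with integer coefficients reduces to a polynomial in $x$ of degree at most $2wK^2$. Put $Q=K^2/\ell$. Then $F^Q|U_Q$ has weight $12wQ$ on $\Gamma_0(\ell)$ and is congruent to $F$. The form $B=(\eta(z)^\ell/\eta(\ell z))^{24/(\ell-1)}$ has weight $12$ and is congruent to $1$. Its only zero is at the cusp $0$, with order $\ell+1$. Hence $(F^Q|U_Q)/B^{wQ}$ is an integer polynomial of degree at most $(\ell+1)wQ \le 2wK^2$ in the Hauptmodul $(\eta(\ell z)/\eta(z))^{24/(\ell-1)}$. This Hauptmodul reduces to $x$, which proves the claim.

Next, we have
$$
\Delta[s]=\frac1K \sum_{b \bmod K} e(-bs/K)\, \Delta(z+b/K).
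$$
Let $A \in \Gamma_0(K^2)$ have upper left entry $a$. Then $\left(\begin{smallmatrix} 1&a^2b/K\\0&1 \end{smallmatrix}\right) A \left(\begin{smallmatrix} 1&-b/K\\0&1 \end{smallmatrix}\right)$ lies in $\SL_2(\Z)$, and so
\begin{equation} \label{diamond}
\Delta[s]\,|\,A=\Delta[a^2s].
\end{equation}
Any polynomial in the $x[s]$ over $\F_\ell$ lifts to an integer polynomial in the $\Delta[s]$. Inserting powers of $E_4^3$ turns the lift into a modular form on $\Gamma_1(K^2)$. By \eqref{diamond} and Proposition \ref{dr}, every relation among the $x[s]$ over $\F_\ell$ survives the substitution $s \mapsto us$. These relations span the relations over $k$. Thus each $\tau_u$ is a well-defined automorphism of $E_K$ fixing $k(x)$.

Let $y$ be a polynomial in the $x[s]$ over $\F_\ell$. By \eqref{diamond}, the coefficients of
\begin{equation} \label{charpoly}
\prod_{u \in \mathcal S} (Y-\tau_u y)
\end{equation}
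lift to forms on $\Gamma_0(K^2)$, so they lie in $k[x]$. If $y$ is fixed by all $\tau_u$, separability now gives $y \in k(x)$. The fixed field of the $\tau_u$ is generated over $k$ by such $y$, so it equals $k(x)$. This proves the first two assertions.

Finally, take $y=x[s]$. The coefficient of $Y^{|\mathcal S|-w}$ in \eqref{charpoly} then lifts to weight $12w$, so it has degree at most $2wK^2$ in $1/j$. This is the last assertion.
\end{proof}

By Lemmas \ref{noell} and \ref{EK} we have $F_m \cap E_K=k(j)$, and therefore
\begin{equation} \label{product}
\Gal(F_mE_K/k(j)) = \mathcal G_m \times \Gal(E_K/k(j)).
\end{equation}

\begin{lem} \label{action}
If $G \in F_m$, then $G[s] \in F_mE_K$, and $(\sigma,\tau_u)$ sends $G[s]$ to $(\sigma G)[us]$.
\end{lem}

\begin{proof}
As $F_m/k(x)$ is finite and separable and $k$ is perfect, we can write $G=\sum_{i=0}^{K-1} x^iG_i^K$ with $G_i \in F_m$. The exponents of $G_i^K$ are divisible by $K$, so
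$$
G[s]=\sum_{i=0}^{K-1} (x^i)[s]\, G_i^K, \qquad (x^i)[s]=\sum_{s_1+\cdots+s_i=s} x[s_1]\cdots x[s_i].
$$
The second formula shows that $\tau_u$ sends $(x^i)[s]$ to $(x^i)[us]$. The first, applied to $G$ and to $\sigma G$, then gives the result.
\end{proof}

The point of the next lemma is that the exponent of $j$ does not depend on $m$.

\begin{lem} \label{integral}
If $G \in V_m$, then $j^{18K^2}G[s]$ is integral over $k[j]$.
\end{lem}

\begin{proof}
We begin with $G=f$. Define operators $D_i$ on $\mathcal P$ termwise by $D_iq^\beta=\binom{\beta}{i}q^\beta$. By Lucas' theorem, $\binom{\beta}{i}$ modulo $\ell$ depends only on $\beta$ modulo $K'$, where $K'$ is the least power of $\ell$ exceeding $i$. For $i \ge 1$ we have $K' \le 3i$. So Lemma \ref{EK}, applied with the modulus $K'$, shows that $j^{18i^2}D_ix$ is integral over $k[j]$. Since $1/x=j$, the same is true of $j^{18i^2}(D_ix)/x$.

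The map $y \mapsto \sum_i (D_iy)\varepsilon^i$ is a ring homomorphism $\mathcal P \to \mathcal P[[\varepsilon]]$, because it multiplies $q^\beta$ by $(1+\varepsilon)^\beta$. From $f^{-h}=x$ we obtain
$$
\sum_{i \ge 0} \frac{D_if}{f}\, \varepsilon^i = \Bigl(1+\sum_{i \ge 1} \frac{D_ix}{x}\, \varepsilon^i \Bigr)^{-1/h}.
$$
Thus $(D_if)/f$ is a linear combination over $\F_\ell$ of products $\prod_\mu (D_{i_\mu}x)/x$ with $\sum_\mu i_\mu=i$. Here $\sum_\mu i_\mu^2 \le i^2$, and $f$ is integral over $k[j]$. So $j^{18i^2}D_if$ is integral over $k[j]$. The functions $\binom{\beta}{i}$ with $0 \le i<K$ form a basis for the $k$-valued functions on $\Z/K\Z$. Hence $f[s]$ is a linear combination of $D_0f,\dots,D_{K-1}f$, and the case $G=f$ follows.

By linearity it remains to treat $G=f_\gamma$, where $\gamma=\left(\begin{smallmatrix} a&b\\0&d \end{smallmatrix}\right)$. The substitution $q^\beta \mapsto e(b\beta/d)q^{a\beta/d}$ embeds $k((q^{1/h}))$ in $\mathcal P$. It takes $j$ to $j_\gamma$ and $f[sd/a]$ to $f_\gamma[s]$. Therefore $j_\gamma^{18K^2}f_\gamma[s]$ is integral over $k[j_\gamma]$, and so over $k[j]$. Finally, $j/j_\gamma$ is the reduction of $\Delta(\gamma z)/\Delta(z)$. It is integral over $k[j]$, because $a^{12}\Delta(\gamma z)/\Delta(z)$ is integral over $\Z[j]$ \cite[Chapter 12]{La} and $\ell \nmid a$. Multiplying by $(j/j_\gamma)^{18K^2}$ completes the proof.
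\end{proof}

\section{Two Lemmas}
Let $J \ge 1$ be a power of $\ell$, and take $K=g^2J$ as the modulus of dissection. Put
$$
\mathcal A := \{\, s \in \Z/K\Z : s \equiv -m/h \ (\mathrm{mod}\ g) \,\}.
$$
This set has $K/g$ elements, and $\mathcal S$ acts on it transitively. By \eqref{fgamma}, every exponent occurring in $V_m$ has its class in $\mathcal A$. For $G \in V_m$ and $s \in \mathcal A$ we define
$$
W(G,s) := G[s-gJ]\,G[s+gJ]-G[s]^2.
$$
Our first lemma says that these series cannot vanish to high order on average.

\begin{lem} \label{upper}
Let $\mathcal L$ contain one generator of each line in a finite $\mathcal G_m$-stable set of lines in $V_m$. Then $W(G,s) \neq 0$ for all $G \in \mathcal L$ and $s \in \mathcal A$, and
\begin{equation} \label{valence}
\sum_{G \in \mathcal L} \sum_{s \in \mathcal A} \max\{0, \ord W(G,s)\} \le |\mathcal L|\,(12K^3+4m).
\end{equation}
In particular, the sum is $O(|\mathcal L|J^3)$ if $J^3 \ge m$.
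\end{lem}

\begin{proof}
For $u \in \mathcal S$ we have $ugJ \equiv gJ \pmod K$. So by Lemma \ref{action},
\begin{equation} \label{Waction}
(\sigma,\tau_u)\, W(G,s)=W(\sigma G,us).
\end{equation}
Let $s_0$ be the class of $\ord G$. Then $G[s_0]^2$ has order $2\ord G$, while $G[s_0-gJ]G[s_0+gJ]$ has larger order. Hence $W(G,s_0) \ne 0$. By \eqref{product} we may take $\sigma=1$ and any $u \in \mathcal S$ in \eqref{Waction}. It follows that $W(G,s) \neq 0$ for every $s \in \mathcal A$.

Now consider the nonzero element
$$
\Pi := \prod_{G \in \mathcal L} \prod_{s \in \mathcal A} j^{36K^2} W(G,s)
$$
of $F_mE_K$. By \eqref{Waction}, each automorphism multiplies $\Pi$ by an element of $k^\times$, that is, by a root of unity. So a positive power of $\Pi$ lies in $k(j)$. By Lemma \ref{integral} this power is a polynomial in $j$. As $\ord j=-1$, we get $\ord \Pi \le 0$, which gives
\begin{equation} \label{signed}
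\sum_{G \in \mathcal L} \sum_{s \in \mathcal A} \ord W(G,s) \le 36K^2\, |\mathcal L|\, \frac Kg \le 12K^3 |\mathcal L|.
\end{equation}

It remains to bound the negative terms. Fix $G$, and put $\pi(s)=\max\{0,-\ord G[s]\}$. By \eqref{fgamma}, the only possible negative exponents of $G$ are $-m/(hd^2)$ with $d \mid m$. Each of them lies in just one class $s$. Hence
$$
\sum_{s \in \mathcal A} \pi(s) \le \sum_{d \mid m} \frac{m}{hd^2} < m.
$$
Since $-\ord W(G,s) \le \pi(s-gJ)+2\pi(s)+\pi(s+gJ)$, the negative terms belonging to $G$ have sum at least $-4m$. Together with \eqref{signed}, this gives \eqref{valence}.
\end{proof}

The second lemma says that a run of congruent partition numbers forces vanishing to high order. Given $0 \le r<m$, let $\alpha$ be as in \eqref{Grm} and put
$$
s_i := \alpha+g(i+J) \in \mathcal A \qquad (0 \le i<J).
$$
Since $g \ge 3$, the $3J$ classes $s_i-gJ$, $s_i$, $s_i+gJ$ are all distinct.

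\begin{lem} \label{lower}
Let $0 \le i<J$, and let $Y \ge 1$ and $c$ be integers. Suppose that $p(m\nu+r) \equiv c \pmod \ell$ for all $\nu \equiv i \pmod J$ with $0 \le \nu<Y$. Then
$$
\ord W(G_{r,m},s_i) \ge Y.
$$
\end{lem}

\begin{proof}
Let $\kappa \in \{0,1,2\}$. The piece $G_{r,m}[\alpha+g(i+\kappa J)]$ consists of the terms of \eqref{Grm} with $\nu \equiv i+\kappa J \pmod{gJ}$. As $0 \le i+\kappa J<gJ$, the hypothesis gives
\begin{equation} \label{model}
G_{r,m}[\alpha+g(i+\kappa J)] = \frac{c\,q^{\alpha+g(i+\kappa J)}}{1-q^K} + O(q^{\alpha+gY}).
\end{equation}
The three main terms are in geometric progression, so their contribution to $W$ is zero. Each has order at least $\alpha \ge -1/3$. Therefore $\ord W(G_{r,m},s_i) \ge 2\alpha+gY \ge Y$.
\end{proof}

\section{Proofs of Theorems \ref{main1}, \ref{main2} and \ref{main3}}
Each proof applies Lemma \ref{upper} to one of the sets of lines in Lemma \ref{lines}. For fixed $m$ the series $G_{r,m}$ are nonzero and have no exponents in common, so they span distinct lines.

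\begin{proof}[Proof of Theorem \ref{main1}]
Let $0 \le r_0<t$. Write $t=\ell^bm$ with $\ell \nmid m$, and $r_0=m\nu_0+r$ with $0 \le r<m$. Suppose that $Y \ge 1$ is an integer with $mY \le n_\ell(r_0,t)$. Then
$$
p(m\nu+r) \equiv p(r_0) \pmod \ell
$$
for all $\nu \equiv \nu_0 \pmod{\ell^b}$ with $0 \le \nu<Y$.

Let $J$ be the least power of $\ell$ with $J \ge \max\{\ell^b,m^{1/3}\}$. Lemma \ref{lower} applies to each of the $J/\ell^b$ values $0 \le i<J$ with $i \equiv \nu_0 \pmod{\ell^b}$. By Lemma \ref{upper} and Lemma \ref{lines}(i),
$$
\frac{J}{\ell^b}\, Y \ll m^2J^3.
$$
Hence $n_\ell(r_0,t)$ is finite, and
\begin{equation} \label{refined}
n_\ell(r_0,t) \ll \ell^bm^3J^2 \ll t^3+\ell^bm^{11/3}.
\end{equation}
This proves \eqref{every}.

For \eqref{average} we may assume that $t \ge 5$. Take $m=t$, let $J$ be the least power of $\ell$ with $J^3 \ge t$, and let $R$ be as in Lemma \ref{lines}(ii). For each $r \in R$, Lemma \ref{lower} applies to all $J$ values of $i$ with $Y=\lfloor n_\ell(r,t)/t \rfloor \ge 1$. So Lemma \ref{upper} yields
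$$
J \sum_{r \in R} \Bigl\lfloor \frac{n_\ell(r,t)}{t} \Bigr\rfloor \ll t^2J^3.
$$
Thus $\sum_{r \in R} n_\ell(r,t) \ll t^{11/3}$. The one remaining residue $\delta_t$ is covered by \eqref{every}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $\ell=2$, $m=t$ and $r=\delta_t$, so that $\alpha>0$. Let $J \ge 2$ be the least power of $2$ with $J^3 \ge t$, and put
$$
G := G_{\delta_t,t}+f(q^t), \qquad Y := \min\{\, t,\ \lfloor n_2(\delta_t,t)/t \rfloor \,\}.
$$
Then \eqref{model} holds for every $i$, with $c=p(\delta_t)$. Moreover,
$$
f(q^t)=q^{-t/3}+O(q^{23t/3}).
$$
There is at most one $i$ for which $-t/3$ lies in one of the classes $s_i$, $s_i \pm gJ$. For every other $i$, the three corresponding pieces of $G$ agree with the main terms in \eqref{model} up to $O(q^Y)$. Those main terms have positive order, so $\ord W(G,s_i) \ge Y$.

By Lemma \ref{lines}(iii) we may take $\mathcal L=\{G\}$ in Lemma \ref{upper}. This gives $(J-1)Y \ll J^3$, and so $Y \ll t^{2/3}$. For large $t$ it follows that $Y<t$, and hence that $n_2(\delta_t,t) \ll t^{5/3}$. The finitely many remaining primes are covered by Theorem \ref{main1}.
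\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Take $\ell=3$ and $m=t^2$, where $t \ge 5$ is prime. Let $R$ be as in Lemma \ref{lines}(ii), and let $J$ be the least power of $3$ with $J^3 \ge t^2$. Given $Y \ge 1$, call a pair $(r,i)$ with $r \in R$ and $0 \le i<J$ \emph{constant} if
$$
p(t^2\nu+r) \equiv c \pmod 3
$$
for all $\nu \equiv i \pmod J$ with $0 \le \nu<Y$. By Lemmas \ref{upper} and \ref{lower}, the number of constant pairs is at most $Ct^2J^3/Y$ for an absolute constant $C$.

Choose $Y=\lceil 4CtJ^2 \rceil$. Then at most $tJ/4$ of the $(t-1)J$ pairs are constant, so at least $tJ/2 \ge t^{5/3}/2$ are not. Each pair that is not constant supplies an integer $n=t^2\nu+r$ with
\begin{equation} \label{supply}
n<t^2Y \ll t^{13/3}, \qquad t \mid 24n-1, \qquad p(n) \not\equiv c \pmod 3.
\end{equation}
Different pairs supply different integers.

Now let $t$ run over the primes in $(T,2T]$, where $T=\theta X^{3/13}$. If the absolute constant $\theta>0$ is small enough, all the integers in \eqref{supply} are at most $X$. For large $X$ we have $T^5>24X$, so each $n$ arises from at most four primes $t$. The number of distinct $n$ obtained is therefore
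$$
\gg \frac{T}{\log T}\, T^{5/3} \gg \frac{X^{8/13}}{\log X}. \qedhere
$$
\end{proof}

\section{Concluding Remarks}
Our exponents are unlikely to be the true ones. If $p(n)$ behaves randomly modulo $\ell$, then $n_\ell(r,t)$ should be at most $t^{1+o(1)}$. The bound \eqref{refined} shows where the loss lies. The term $t^3$ would remain even if there were no pole, and it is what we obtain when $t$ is a power of $\ell$. The pole accounts for the further factor $t^{2/3}$.

Theorem \ref{main3} implies that, for each large $X$, at least two residues modulo $3$ are each taken by $\gg X^{8/13}/\log X$ of the values $p(n)$ with $n \le X$. Since $W$ detects only whether a run is constant, the argument does not say which two. In particular, it does not show that $3$ divides $p(n)$ infinitely often.

\end{document}
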